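\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{setx}[thmx]{Setup}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\DPic}{DPic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Rig}{Rig}
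\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\cone}{cone}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\DPb}{\overline{\DPic}}
\newcommand{\cD}{\mathcal D}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\cj}[1]{{}^{\tau}\!#1}

\title{Spherical Twists over Number Fields for Skew Group Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G\subset\SL(d)$ be a finite abelian group whose weights satisfy no short relations, with $d\geqslant5$. We prove that every number field is the field of definition of a spherical module over the single algebra $k[x_1,\dots,x_d]\#G$. As a consequence, the discrete part of its derived autoequivalence group is not finitely generated, and its space of stability conditions has a different connected component for each number field. Over $\Qb$, the absolute Galois group acts faithfully on the autoequivalences and on these components. We transfer these results to crepant resolutions, and give a Gorenstein order of dimension three with the same behaviour.
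\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Twists around spherical objects and functors \cite{ST,AL} are the main source of symmetries of Calabi--Yau categories. Godinho \cite{Go} builds such twists from finite dimensional quotients of Gorenstein orders, and deduces that certain skew group algebras and $G$-Hilbert schemes have many autoequivalences. This raises the question of how large the whole group is, and whether constructions of this kind can generate it.

Mirror symmetry suggests an answer. Apart from automorphisms and shifts, the autoequivalences should be monodromy transformations over a K\"ahler moduli space, whose fundamental group is finitely generated. This picture is supported by the results of Ishii and Uehara for $A_n$-singularities \cite{IU}, and of Bayer and Bridgeland for K3 surfaces of Picard rank one \cite{BB}. For the crepant resolution of $\C^3/\Z_3$, Bayer and Macr\`i computed the subgroup preserving a component of the stability manifold, and conjectured that it is the whole group \cite{BM}. Monodromy actions in toric settings are constructed in \cite{HLS,SVdB}.

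We show that, from dimension five onwards, this picture fails for most abelian quotient singularities. The reason is arithmetic. A skew group algebra of a diagonal group is defined over $\Q$, as are its vertex idempotents, so any construction starting from these data is Galois invariant. Its spherical objects turn out to be as far from Galois invariant as possible.

Let $k$ be an algebraically closed field of characteristic zero, for instance $\C$ or $\Qb$. For $\tau\in\Aut(k)$, write $\cj X$ for the conjugate of a module $X$ over an algebra defined over $\Q$. We call $K\subset k$ \emph{the field of definition} of $X$ if $X$ is defined over $K$, and $\cj X\cong X$ holds only when $\tau$ fixes $K$ pointwise.

\subsection{Exceptional modules}

Exceptional representations of an acyclic quiver are defined over $\Z$ \cite{CB}. Our first result shows that one tensor product of two quivers behaves in the opposite way. A \emph{star} is a poset consisting of an antichain and a greatest element.

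\begin{thmx}[\ref{poset thm}]\label{A}
There is a finite star $\sS$ such that every number field is the field of definition of an exceptional representation of $\sS\times\sS$.
\end{thmx}

Let $N$ be the number of minimal elements of $\sS$. It is an absolute constant which can be read off from the proof. We have not tried to make it small.

\subsection{Skew-group algebras}

\begin{setx}\label{B}
Let $d\geqslant5$ and $R=k[x_1,\dots,x_d]$. Let $G\subset\SL(d,k)$ be a finite diagonal group which is \emph{$N$-large}: every invariant Laurent monomial with all exponents in $[-N,N]$ is a power of $x_1\cdots x_d$. Put $A=R\#G$.
\end{setx}

\begin{thmx}[\ref{spherical thm}]\label{C}
Under Setup \ref{B}, every number field $K$ is the field of definition of a finite dimensional spherical $A$-module $E_K$.
\end{thmx}

Write $T_K$ for the twist around $E_K$. The derived Picard group $\DPic(A)$ contains continuous families of automorphisms. To discard them, we pass to its image $\DPb(A)$ in the group of permutations of the rigid objects with finite dimensional cohomology.

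\begin{thmx}[\ref{group thm}]\label{D}
Under Setup \ref{B}, the group $\DPb(A)$ is not finitely generated. Indeed, finitely many of its elements, together with all autoequivalences defined over a given number field, generate a subgroup containing only finitely many of the twists $T_K$. If $k=\Qb$, then $\Gal(\Qb/\Q)$ acts faithfully on $\DPb(A)$.
\end{thmx}

In particular, twists around quotients of $A$ by vertex idempotents, as in \cite{Go}, do not generate the group. Neither does the action of any finitely generated fundamental group.

Let $\cD_0\subset\Db(\modu A)$ be the subcategory of complexes supported at the origin, and let $\widehat A$ be the completion of $A$ there.

\begin{thmx}[\ref{stab thm}, \ref{tilting thm}]\label{E}
Assume Setup \ref{B}.
\begin{enumerate}
\item For each number field $K$, the stability manifold $\Stab(\cD_0)$ has a connected component whose pointwise stabiliser in $\Aut(k)$ is $\Aut(k/K)$. If $k=\Qb$, then $\Gal(\Qb/\Q)$ acts faithfully on the set of components.
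\item The tilting complexes $T_K(\widehat A)$ lie in pairwise distinct classes under iterated silting mutation.
\end{enumerate}
\end{thmx}

\subsection{Crepant resolutions}

Kawamata's McKay correspondence \cite{Ka} turns this into geometry.

\begin{corx}[\ref{crepant cor}]
Under Setup \ref{B} with $k=\C$, let $Y\to\C^d/G$ be a projective crepant resolution. Then the Fourier--Mukai autoequivalences of $Y$ induce a group of permutations of the compactly supported rigid objects which is not finitely generated. The category of complexes supported over the origin has a stability manifold with infinitely many components.
\end{corx}

\subsection{Examples}

Setup \ref{B} covers the hypersurfaces $y_1\cdots y_d=z^n$ with $n>2N$, which have projective crepant resolutions. It also covers almost all Gorenstein cyclic quotients of large prime order (\ref{examples}). In \S\ref{threefold sec} we give a Gorenstein order of Krull dimension three for which Theorems \ref{D} and \ref{E}(1) hold. That order has infinite global dimension.

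We do not settle the case of polynomial rings in three or four variables. In particular, we do not decide whether the group is finitely generated for $G\text{-}\mathrm{Hilb}(\C^3)$. Remark \ref{two variables} shows that our method cannot apply there.

\subsection{Further connections to the literature}

Nordskova \cite{No} showed that the stability manifold of a quintic threefold can be disconnected, using an automorphism which fixes a stability condition and exchanges two orthogonal spherical objects. Ouchi and Yoshida \cite{OY} replaced the automorphism by a Galois action, and obtained many more projective examples. The fixed locus argument in the proof of \ref{stab thm} is theirs. The new point here is the supply of spherical objects, which realises all number fields on one toric space.

Encoding equations by incidences goes back to von Staudt, and for matrices to von Neumann \cite{vN}. It underlies Mn\"ev's universality theorem \cite{Mn} and the instances of Murphy's law in \cite{Va,Pa,Je}. See also the Belyi-type theorem of \cite{EV}. Those results tolerate extra parameters and redundant equations, whereas a spherical object tolerates neither. We must also use one fixed list of equations for all number fields. Finally, the passage from exceptional to spherical objects in \S\ref{sph sec} is a graded version of a construction in \cite{ST}.

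\section{Conventions and summary of known results}

\subsection{Conventions}

A number field is a subfield of $k$ which is finite over $\Q$. We use two standard facts. The fixed field of $\Aut(k/L)$ is $L$, for any subfield $L$. A finitely generated field contains only finitely many number fields.

Linear maps are composed from right to left. A representation of a poset is a functor from it to vector spaces, and it is \emph{exceptional} if its self-extensions are $k$ in degree zero and vanish otherwise.

\subsection{Skew-group algebras}\label{skew conv}

Give $R=k[x_1,\dots,x_d]$ its $\Z^d$-grading, and put $\one=(1,\dots,1)$. A $\Z^d$-graded $R$-module is the same as a representation of the poset $\Z^d$. Let $G$ be a finite diagonal group, and let $M\subset\Z^d$ be the lattice of invariant Laurent monomials. Modules over $A=R\#G$ are $\Z^d/M$-graded $R$-modules. The one dimensional modules $S_\chi$ killed by all $x_i$, for $\chi\in\Z^d/M$, are the \emph{vertex simples}. They generate $\cD_0$, and their classes form a basis of $K_0(\cD_0)$.

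For finite dimensional $\Z^d$-graded modules $X$ and $Y$, the space $\Ext^*_R(X,Y)$ is $\Z^d$-graded, and its degree zero part is $\Ext^*$ in the category of graded modules. It is computed by the Koszul complex
\begin{equation}\label{koszul}
\Hom_k\bigl(X\otimes\textstyle\bigwedge^\bullet\langle x_1,\dots,x_d\rangle,\ Y\bigr).
\end{equation}
Taking invariants, and using the self-duality of this complex, gives
\begin{equation}\label{ext formulas}
\Ext^i_A(X,Y)=\bigoplus_{\mu\in M}\Ext^i_R(X,Y)_\mu,\qquad
\Ext^i_R(X,Y)_\mu\cong\bigl(\Ext^{d-i}_R(Y,X)_{-\one-\mu}\bigr)^*.
\end{equation}

The presentation of $A$ by the McKay quiver with commutativity relations gives $A=k\otimes_\Q A_\Q$. So each $\tau\in\Aut(k)$ is a ring automorphism of $A$ and of $\widehat A$. Twisting by it gives the conjugation $X\mapsto\cj X$ of modules, bimodules and complexes, which applies $\tau$ to all matrix entries. It fixes the vertex simples, and so acts trivially on $K_0(\cD_0)$.

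\subsection{Autoequivalences}\label{auto conv}

Let $\DPic(A)$ be the group of two-sided tilting complexes over $A$. Let $\Rig(A)$ be the set of isomorphism classes of complexes $X$ with finite dimensional total cohomology and $\Ext^1_A(X,X)=0$. The first condition says that $\bigoplus_i\Hom(P,X[i])$ is finite dimensional for all perfect $P$. Hence $\DPic(A)$ and $\Aut(k)$ both act on $\Rig(A)$. We write $\DPb(A)$ for the image of $\DPic(A)$ in the permutations of $\Rig(A)$.

\begin{lemma}\label{fg field}
Every element of $\DPic(A)$ is defined over a finitely generated subfield of $k$.
\end{lemma}
\begin{proof}
A two-sided tilting complex is perfect on each side, so its total cohomology is finitely generated over the noetherian ring $A^{\mathrm{op}}\otimes_kA$. It is therefore isomorphic to a bounded complex of finitely presented bimodules. Only finitely many scalars occur in such a complex.
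\end{proof}

If $G\subset\SL(d,k)$, then $A$ is a Gorenstein order of dimension $d$. Over such an order there is Serre duality
\begin{equation}\label{serre}
\Ext^i_A(E,X)\cong\Ext^{d-i}_A(X,E)^*
\end{equation}
for $X\in\Db(\modu A)$ and perfect $E\in\cD_0$ \cite[\S3]{IR}. We call such an $E$ \emph{spherical} if $\Ext^*_A(E,E)\cong k\oplus k[-d]$. In that case the twist
\begin{equation}\label{twist}
T_E(X)=\cone\bigl(\RHom_A(E,X)\otimes_kE\to X\bigr)
\end{equation}
is an autoequivalence \cite{ST,AL}. It is given by a two-sided tilting complex, which is defined over any field over which $E$ is defined. It restricts to an autoequivalence of $\cD_0$.

\section{Exceptional modules over number fields}

We prove Theorem \ref{A} in three steps. We first find one system of matrix equations which has unobstructed rigid solutions over every number field. We then rewrite the equations as inclusions between subspaces, and finally as a representation of a poset.

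\subsection{Setting}

\begin{definition}
A \emph{system} is a finite quiver $Q$ with a finite list of equations $r^+=r^-$. Here $r^+$ and $r^-$ are $\N$-linear combinations of paths, possibly trivial, from a vertex $s(r)$ to a vertex $t(r)$. A \emph{solution} is a finite dimensional representation $X$ of $Q$ satisfying the equations. Its \emph{deformation complex} $C(X)$, placed in degrees $0,1,2$, is
\[
\bigoplus_{v\in Q_0}\End(X_v)\to\bigoplus_{a\in Q_1}\Hom(X_{s(a)},X_{t(a)})\to\bigoplus_r\Hom(X_{s(r)},X_{t(r)}).
\]
The first map sends $\xi$ to $(\xi_{t(a)}X_a-X_a\xi_{s(a)})_a$. The second is the derivative of $(r^+-r^-)_r$ at $X$.
\end{definition}

We allow minus signs when writing equations, since negative terms can be moved to the other side.

\begin{definition}
A \emph{pattern} is a finite set $I$ with a set $Z$ of ordered pairs of distinct elements of $I$. A \emph{configuration} of this pattern is a finite dimensional space $W$ with subspaces $W_i$, $i\in I$, such that $W_i\subset W_j$ for $(i,j)\in Z$. Its \emph{deformation complex} $C(W)$ is
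\[
\End(W)\to\bigoplus_{i\in I}\Hom(W_i,W/W_i)\to\bigoplus_{(i,j)\in Z}\Hom(W_i,W/W_j).
\]
The first map is restriction followed by projection. The $(i,j)$ component of the second sends $(\xi_i)$ to $\xi_i-\xi_j|_{W_i}$, taken modulo $W_j$.
\end{definition}

In both cases $H^0$ is the endomorphism algebra, and $H^1$ classifies deformations over $k[\varepsilon]=k[\varepsilon]/(\varepsilon^2)$. In a deformation of a configuration, the subspaces lift to direct summands of $W\otimes k[\varepsilon]$ satisfying the same inclusions.

We call a solution or a configuration \emph{exceptional} if $H^0=k$ and $H^1=H^2=0$. Equivalently, its endomorphisms are scalars, its deformations over $k[\varepsilon]$ are trivial, and its deformation complex has Euler characteristic $1$.

\subsection{A universal system}

\begin{prop}\label{universal}
There is a system such that every number field is the field of definition of one of its exceptional solutions.
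\end{prop}

\begin{proof}
The quiver has two vertices. In our solutions they carry the spaces $k$ and $V$. The arrows are
\[
h,e,z\colon V\to V,\qquad v,w,u\colon k\to V,\qquad \ell\colon V\to k,\qquad c,t\colon k\to k.
\]
The equations come in five groups. Each group introduces the arrows listed on its right.
\[
\begin{array}{lll}
\text{(a)}& hv=0,\quad he-eh=e; & h,e,v\\
\text{(b)}& 2(hz-zh)=z^2-z; & z\\
\text{(c)}& w=v+ew; & w\\
\text{(d)}& \ell h=c\ell,\quad \ell w=1; & \ell,c\\
\text{(e)}& u=e\bigl(zut+(1-z)(u+w)\bigr),\quad \ell u=0.\qquad & u,t
\end{array}
\]

Let $K$ be a number field. Write $K=\Q(\theta)$ with $\theta$ an algebraic integer, and let $p\in\Z[T]$ be its minimal polynomial. After subtracting a large integer from $\theta$, we may assume that $p$ has nonnegative coefficients. Then $p$ is obtained from $0$ by repeatedly adding $1$ and multiplying by $T$. So there are $\epsilon_0,\dots,\epsilon_{n}\in\{0,1\}$ such that the recursion
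\[
p_0=0,\qquad p_{i+1}=\epsilon_iTp_i+(1-\epsilon_i)(p_i+1)
\]
gives $p_n=p$. The value of $\epsilon_n$ plays no role.

Let $V$ have basis $b_0,\dots,b_n$, put $b_{n+1}=0$, and define $X$ by
\begin{gather*}
hb_i=ib_i,\qquad eb_i=b_{i+1},\qquad zb_i=\epsilon_ib_i,\qquad v=b_0,\qquad w=\textstyle\sum_ib_i,\\
\ell=b_n^*,\qquad c=n,\qquad t=\theta,\qquad u=\textstyle\sum_ip_i(\theta)b_i.
\end{gather*}
Equations (a)--(d) clearly hold. The first equation of (e) is the recursion, and the second says $p(\theta)=0$. The solution $X$ is defined over $K$, and the scalar $t$ is an isomorphism invariant. Hence $K$ is its field of definition.

We now show that $X$ is exceptional. Write $E_{ij}$ for the matrix unit $b_j\mapsto b_i$.

First keep only the arrows and equations of (a). The terms of the deformation complex then have dimensions $(n+1)^2+1$, $2(n+1)^2+(n+1)$ and $(n+1)^2+(n+1)$, so its Euler characteristic is $1$. The vector $v$ generates $V$ under $e$, so $H^0=k$. The second differential is
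\[
(\dot h,\dot e,\dot v)\longmapsto\bigl(\dot hv+h\dot v,\ [\dot h,e]+[h,\dot e]-\dot e\bigr).
\]
Varying $\dot v$ gives $(b_i,0)$ for $i\geqslant1$. Varying $\dot e$ gives $(0,E_{ij})$ for $i-j\neq1$. The diagonal matrix $\dot h$ with entries $\eta_i$ gives $\bigl(\eta_0b_0,\sum_i(\eta_{i+1}-\eta_i)E_{i+1,i}\bigr)$. These span the target. So $H^2=0$, and hence $H^1=0$.

Now add the remaining groups in order. At each stage, the new arrows and new equations form a two-term subcomplex whose quotient is the previous deformation complex. Its two terms have equal dimension. So it suffices to check that the derivative of the new equations in the new arrows is injective.
\begin{enumerate}
\item[(b)] The derivative multiplies $E_{ij}$ by $2(i-j)+1-\epsilon_i-\epsilon_j$. This is $\pm1$ if $i=j$. Otherwise it is nonzero, because $|1-\epsilon_i-\epsilon_j|\leqslant1$.
\item[(c)] The derivative is $1-e$, which is unipotent.
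\item[(d)] Suppose $\dot\ell(h-n)=\dot c\,\ell$ and $\dot\ell w=0$. Evaluating at $b_n$ gives $\dot c=0$. Then $\dot\ell$ is a multiple of $\ell$, and $\dot\ell w=0$ forces $\dot\ell=0$.
\item[(e)] The first linearised equation is the derivative of the recursion, so it gives $\dot u=\dot t\sum_ip_i'(\theta)b_i$. The second then reads $p'(\theta)\dot t=0$. Since $\theta$ is a simple root, $\dot t=0$ and $\dot u=0$. \qedhere
\end{enumerate}
\end{proof}

\subsection{From systems to configurations}

We use two moves, each of which adds one index to a pattern.
\begin{itemize}
\item \emph{Sum.} If $W_{i_1},\dots,W_{i_m}$ have direct sum, add $W_j=\bigoplus_aW_{i_a}$ and the pairs $(i_a,j)$.
\item \emph{Intersection.} If $W\to\bigoplus_aW/W_{j_a}$ is surjective, add $W_i=\bigcap_aW_{j_a}$ and the pairs $(i,j_a)$.
\end{itemize}

\begin{lemma}\label{moves}
Neither move changes the Euler characteristic of $C(W)$. In any deformation over $k[\varepsilon]$, the new subspace deforms to the sum, respectively the intersection, of the deformed old ones.
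\end{lemma}
\begin{proof}
The new terms in degrees $1$ and $2$ are isomorphic, since $W_j\cong\bigoplus_aW_{i_a}$ in the first case and $W/W_i\cong\bigoplus_aW/W_{j_a}$ in the second. The prescribed inclusions lift these isomorphisms to maps of free $k[\varepsilon]$-modules, and these lifts are again isomorphisms.
\end{proof}

\begin{prop}\label{staudt}
For every system there is a pattern, and a construction $X\mapsto W(X)$ from solutions to configurations of that pattern, with the following properties.
\begin{enumerate}
\item It commutes with conjugation, and $W(X)$ is defined over any field over which $X$ is.
\item $W(X)\cong W(X')$ if and only if $X\cong X'$.
\item If $X$ is exceptional, then so is $W(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W=\bigoplus_{v\in Q_0}\bigl(X_v^1\oplus X_v^2\oplus X_v^3\bigr)$, where each \emph{block} $X_v^i$ is a copy of $X_v$. Write $w_v^i$ for the components of $w\in W$. For an $\N$-linear combination $f$ of paths from $s$ to $t$, and for $i\neq j$, put
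\[
H_{ij}(f)=\{w\in W: w_t^j=f(X)\,w_s^i\},\qquad \Gamma_{ij}(f)=H_{ij}(f)\cap(X_s^i\oplus X_t^j).
\]
Thus $\Gamma_{ij}(f)$ is the graph of $f(X)$.

\smallskip\noindent\emph{Step 1: the variables.} Start with the blocks, and no inclusions. By the sum move, add all sums of blocks, including the subspaces $\{w_v^i=0\}$. Next add the graphs
\[
\Gamma_{12}(1_v),\ \Gamma_{13}(1_v)\quad(v\in Q_0),\qquad\Gamma_{12}(a)\quad(a\in Q_1).
\]
Each comes with a single inclusion, into the sum of its two blocks.

\smallskip\noindent\emph{Step 2: arithmetic.} We claim that any $H_{ij}(f)$ and $\Gamma_{ij}(f)$ can now be added by a sequence of moves which depends only on $f$, $i$ and $j$.

Each of the two is obtained from the other by one move. Indeed, $H_{ij}(f)$ is the direct sum of $\Gamma_{ij}(f)$ and the other blocks. Conversely, $\Gamma_{ij}(f)$ is the intersection of $H_{ij}(f)$ with the subspaces on which the other components vanish.

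Let $\{i,j,l\}=\{1,2,3\}$. For $f$ from $s$ to $t$, and $g$ starting at $t$, we have
\begin{equation}\label{product}
H_{il}(gf)=\bigl(H_{ij}(f)\cap H_{jl}(g)\bigr)\oplus X_t^j.
\end{equation}
For $f$ and $g$ both from $s$ to $t$, the subspace
\[
L=\bigl(H_{il}(f)\cap\{w_s^j=0\}\bigr)\oplus\Gamma_{jl}(g)
\]
is cut out by $w_t^l=f(X)w_s^i+g(X)w_s^j$. Therefore
\begin{equation}\label{sum}
H_{il}(f+g)=\bigl(L\cap H_{ij}(1_s)\bigr)\oplus X_s^j.
\end{equation}
In each intersection above, the defining equations are triangular in distinct blocks, so the intersection move applies. Each sum is direct, because in each case one summand projects injectively to a block on which the other summand has zero component.

Now $\Gamma_{ij}(1_v)=\Gamma_{ji}(1_v)$, so \eqref{product} yields every $H_{ij}(1_v)$. Composing with identities then replaces $H_{ij}(f)$ by $H_{il}(f)$ or $H_{lj}(f)$, and these replacements connect all ordered pairs of indices. So we obtain $H_{ij}(a)$ for all arrows $a$ and all $i\neq j$. Since $H_{ij}(0)=\{w_t^j=0\}$, the claim follows from \eqref{product} and \eqref{sum}.

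\smallskip\noindent\emph{Step 3: the equations.} For each equation $r^+=r^-$, add $\Gamma_{12}(r^+)$ and $H_{12}(r^-)$ under fresh indices, copying them by a one-term sum if necessary. Then add the inclusion
\[
\Gamma_{12}(r^+)\subset H_{12}(r^-),
\]
which holds exactly when $r^+(X)=r^-(X)$. This completes the pattern and the configuration $W(X)$. Property (1) is clear.

\smallskip
A linear map $W(X)\to W(X')$ respecting all subspaces preserves the blocks. By the graphs of Step 1, it acts in the same way on the three copies of each $X_v$, and it commutes with the arrows. Conversely, a morphism $X\to X'$ respects all the subspaces constructed. This proves (2), and shows that $\End W(X)=\End X$.

Consider a deformation of $W(X)$ over $k[\varepsilon]$. The deformed blocks still decompose the ambient module, and by \ref{moves} each sum of blocks deforms to the corresponding sum. So each graph of Step 1 deforms to a graph. The deformed identities are isomorphisms, and we use them to identify the three copies of each deformed $X_v$. The remaining graphs define a deformation $\widetilde X$ of $X$ as a representation of $Q$. The formulas of Step 2 remain valid over $k[\varepsilon]$. So by \ref{moves} and induction, every other subspace deforms to the corresponding subspace for $\widetilde X$. The inclusions of Step 3 say that $\widetilde X$ satisfies the equations. Thus the deformation is isomorphic to $W(\widetilde X)$, and it is trivial if $\widetilde X$ is.

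Finally, we compute the Euler characteristic of $C(W(X))$.
\begin{itemize}
\item The term $\End W$ and the blocks together contribute $3\sum_v\dim\End X_v$.
\item A graph $\Gamma\subset B\oplus B'$ from Step 1, together with its inclusion, contributes
\[
-\dim\Hom(\Gamma,W/\Gamma)+\dim\Hom\bigl(\Gamma,W/(B\oplus B')\bigr)=-\dim\Hom(B,B').
\]
\item The moves contribute zero.
\item The inclusion for $r$ in Step 3 contributes $\dim\Hom(X_{s(r)},X_{t(r)})$.
\end{itemize}
The total is the Euler characteristic of $C(X)$. This proves (3).
\end{proof}

\subsection{From configurations to posets}

Given a pattern $(I,Z)$, let $\sS=I\sqcup\{\top\}$ be the star with greatest element $\top$, and put $\sP=\sS\times\sS$. Let $Z'=Z\cup\{(i,i):i\in I\}$. A configuration $W$ gives a representation $F$ of $\sP$ by
\[
F(\top,\top)=W,\qquad F(i,\top)=F(\top,i)=W_i,\qquad
F(i,j)=\begin{cases}W_i&(i,j)\in Z',\\0&\text{otherwise,}\end{cases}
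\]
in which all maps are inclusions. Two configurations are isomorphic if and only if their representations are.

\begin{lemma}\label{poset ext}
There is an isomorphism $\Ext^*_{\sP}(F,F)\cong H^*(C(W))$.
\end{lemma}
\begin{proof}
The incidence algebra of $\sP$ is the tensor product of two path algebras. Tensoring their standard bimodule resolutions shows that $\Ext^*_\sP(F,F)$ is computed by
\[
\bigoplus_{x}\End F(x)\to\bigoplus_{x\to y}\Hom(F(x),F(y))\to\bigoplus_{(i,j)\in Z'}\Hom(F(i,j),W).
\]
Here $x\to y$ runs over the covering relations, and the last sum runs over the commutative squares with nonzero source.

Define a subcomplex $D$ as follows. In degree $0$, take all summands with $x\neq(\top,\top)$. In degree $1$, take
\begin{enumerate}
\item[(i)] the subspace $\End W_i\subset\Hom(W_i,W)$, for each of $(i,\top)\to(\top,\top)$ and $(\top,i)\to(\top,\top)$;
\item[(ii)] the whole summand $\End W_i$, for each $(i,j)\to(i,\top)$ with $(i,j)\in Z'$;
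\item[(iii)] the whole summand $\Hom(W_i,W_j)$, for each $(i,j)\to(\top,j)$ with $(i,j)\in Z'$.
\end{enumerate}
In degree $2$, take the subspaces $\Hom(W_i,W_j)\subset\Hom(W_i,W)$. The map from $D^0$ to the sum of (i) and (ii) is triangular with diagonal entries $\pm1$, so it is bijective. The terms (iii) map isomorphically onto $D^2$. Hence $D$ is acyclic.

The quotient by $D$ is
\[
\End W\to\bigoplus_{i\in I}\Hom(W_i,W/W_i)^{\oplus2}\to\bigoplus_{(i,j)\in Z'}\Hom(W_i,W/W_j).
\]
The $(i,i)$ component of its second map is the difference of the two copies of $\Hom(W_i,W/W_i)$. So $C(W)$ embeds diagonally in this complex, with acyclic quotient.
\end{proof}

\begin{theorem}\label{poset thm}
There is a finite star $\sS$ such that every number field $K$ is the field of definition of an exceptional representation $F_K$ of $\sP=\sS\times\sS$.
\end{theorem}
\begin{proof}
Apply \ref{staudt} to the system of \ref{universal}, and then apply \ref{poset ext}.
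\end{proof}

From now on we fix this star, write $I=\{0,\dots,m\}$, and put $N=m+1$.

\section{Applications to skew group algebras and crepant resolutions}

\subsection{Spherical modules}\label{sph sec}

A star can be folded out of a triangle in $\Z^2$, so four variables suffice to hold $\sP$.

\begin{lemma}\label{graded}
Let $d\geqslant4$. Every number field $K$ is the field of definition of a finite dimensional $\Z^d$-graded $R$-module $E_K$, concentrated in degrees $[0,m]^4\times\{0\}^{d-4}$, such that $\Ext^*_R(E_K,E_K)_0=k$.
\end{lemma}
\begin{proof}
Let $U=\{(a,b)\in\Z^2: 0\leqslant a,b\leqslant m,\ a+b\geqslant m\}$. Define $f\colon U\to\sS$ by sending $(i,m-i)$ to $i$, and all other points to $\top$. Define $g\colon\sS\to U$ by $g(i)=(i,m-i)$ and $g(\top)=(m,m)$. Both maps preserve the order, $fg$ is the identity, and
\[
f(u)\leqslant s\iff u\leqslant g(s).
\]
The products $\pi=f\times f$ and $\gamma=g\times g$, between $\Omega=U\times U$ and $\sP$, have the same properties.

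The indecomposable injective representation of a finite poset at $s$ is $k$ on $\{x\leqslant s\}$ and zero elsewhere. So the exact functor $\pi^*$ sends the injective at $s$ to the injective at $\gamma(s)$. Since $\gamma$ is an order embedding and $\pi$ is surjective, $\pi^*$ is fully faithful on injectives. It therefore preserves all $\Ext$ groups.

Regard $\Omega$ as a subset of $\Z^4\times\{0\}\subset\Z^d$. It is a down-set inside the up-set of $\Z^d$ which it generates. Extension by zero from an up-set is an exact left adjoint of restriction, and from a down-set it is an exact right adjoint. Restriction is exact too, so both extensions preserve all $\Ext$ groups.

Let $E_K$ be the extension by zero of $\pi^*F_K$. The functors used are fully faithful, defined over $\Q$, and preserve $\Ext$. So the statement follows from \ref{poset thm}.
\end{proof}

\begin{setup}\label{setup}
Let $d\geqslant5$, let $G\subset\SL(d,k)$ be a finite diagonal group with $M\cap[-N,N]^d\subset\Z\one$, and put $A=R\#G$. We regard $E_K$ as an $A$-module by reducing its grading modulo $M$.
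\end{setup}

\begin{theorem}\label{spherical thm}
Under Setup \ref{setup}, the $A$-module $E_K$ is spherical, and its field of definition is $K$.
\end{theorem}
\begin{proof}
Write $E=E_K$. It is perfect, since $A$ has finite global dimension. By \eqref{koszul}, any degree $\mu$ occurring in $\Ext^*_R(E,E)$ has the form $b-a-\delta$, with $a,b\in[0,m]^4\times\{0\}$ and $\delta\in\{0,1\}^d$. So $\mu\in[-N,N]^d$ and $\mu_5\in\{0,-1\}$. If also $\mu\in M$, then $\mu$ is a multiple of $\one$, and hence is $0$ or $-\one$.

Both $0$ and $-\one$ lie in $M$. The degree $0$ part is $k$, by \ref{graded}. The degree $-\one$ part is then $k[-d]$, by \eqref{ext formulas}. So $E$ is spherical.

Similarly, a degree $\mu\in M$ occurring in $\Hom_R(E,\cj E)$ lies in $[-N,N]^d$ and has $\mu_5=0$, so $\mu=0$. Thus every $A$-linear isomorphism $E\to\cj E$ is $\Z^d$-graded, and \ref{graded} gives the field of definition.
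\end{proof}

\begin{example}\label{examples}
(1) Let $G$ consist of the diagonal matrices $g\in\SL(d,k)$ with $g^n=1$, so that $k^d/G$ is the hypersurface $y_1\cdots y_d=z^n$. Then $M=n\Z^d+\Z\one$, and $G$ is $N$-large whenever $n>2N$. These singularities have projective crepant resolutions \cite{DHZ}.

(2) Let $r>2N$ be prime and $G=\frac1r(a_1,\dots,a_d)$, with $\sum a_i\equiv0\pmod r$. A vector $\mu\in[-N,N]^d\setminus\Z\one$ is not a multiple of $\one$ modulo $r$. So it lies in $M$ for a proportion $1/r$ of the weight vectors. Hence all but a proportion $(2N+1)^d/r$ of the weight vectors give $N$-large groups. The corresponding singularities are isolated.
\end{example}

\subsection{Derived autoequivalences}

Write $T_K=T_{E_K}$, which is defined over $K$. The vertex simples lie in $\Rig(A)$, since no $x_i$ is invariant. The next lemma recovers $K$ from the twist.

\begin{lemma}\label{detect}
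Under Setup \ref{setup}, for each number field $K$ there is a vertex simple $S$ such that $\cj{(T_KS)}\cong T_KS$ if and only if $\tau\in\Aut(k/K)$.
\end{lemma}
\begin{proof}
Let $S$ be a simple submodule of $E_K$, so that $\Ext^d_A(E_K,S)\neq0$ by \eqref{serre}. The long exact sequence of \eqref{twist} gives
\[
H^{d-1}(T_KS)\cong\Ext_A^d(E_K,S)\otimes_kE_K.
\]
If $\tau$ fixes $T_KS$, then it fixes a nonzero direct sum of copies of $E_K$. By the Krull--Schmidt theorem it fixes $E_K$, and so it fixes $K$ pointwise. The converse holds because $T_K$ and $S$ are defined over $K$.
\end{proof}

For a subfield $L\subset k$, let $H_L\subset\DPb(A)$ be the subgroup of elements commuting with the action of $\Aut(k/L)$ on $\Rig(A)$. It contains every autoequivalence defined over $L$.

\begin{theorem}\label{group thm}
Assume Setup \ref{setup}.
\begin{enumerate}
\item The twist $T_K$ lies in $H_L$ if and only if $K\subset L$.
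\item For any number field $L$, a subgroup of $\DPb(A)$ generated by $H_L$ and finitely many further elements contains $T_K$ for only finitely many $K$. In particular, $\DPb(A)$ is not finitely generated.
\item If $k=\Qb$, then the conjugation action of $\Gal(\Qb/\Q)$ on $\DPb(A)$ is faithful.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $S$ as in \ref{detect}. If $\tau$ commutes with $T_K$ on $\Rig(A)$, then $\cj{(T_KS)}\cong T_K(\cj S)\cong T_KS$, and so $\tau$ fixes $K$ pointwise. This proves (3). It also shows that $T_K\in H_L$ implies $\Aut(k/L)\subset\Aut(k/K)$, that is, $K\subset L$. The converse is clear, so (1) holds.

For (2), by \ref{fg field} there is a finitely generated field $L'\supset L$ over which the further generators are defined. The subgroup then lies in $H_{L'}$. Now apply (1), and recall that $L'$ contains only finitely many number fields.
\end{proof}

\begin{remark}
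If $e$ is a sum of vertex idempotents, then the bimodule $AeA$ is defined over $\Q$. So whenever the twist $\RHom_A(AeA,-)$ studied in \cite{Go} is an equivalence, it lies in $H_\Q$. The group generated by all these twists therefore contains no $T_K$ with $K\neq\Q$.
\end{remark}

\subsection{Stability conditions and tilting complexes}

Let $\Stab(\cD_0)$ be the space of stability conditions satisfying the support property with respect to $K_0(\cD_0)$. It is Hausdorff, and the central charge defines a local homeomorphism to $\Hom(K_0(\cD_0),\C)$ \cite{Bri}. The group $\Aut(k)$ acts by homeomorphisms, conjugating the semistable objects and leaving the central charge unchanged. Fix a stability condition $\sigma_0$ whose heart is the finite length category $\mathcal A_0$ generated by the vertex simples. It is fixed by $\Aut(k)$.

\begin{theorem}\label{stab thm}
Under Setup \ref{setup}, let $\mathcal C_K$ be the connected component of $\Stab(\cD_0)$ containing $T_K\sigma_0$. Its pointwise stabiliser in $\Aut(k)$ is $\Aut(k/K)$. Hence the components $\mathcal C_K$ are pairwise distinct. If $k=\Qb$, then $\Gal(\Qb/\Q)$ acts faithfully on $\pi_0\Stab(\cD_0)$.
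\end{theorem}
\begin{proof}
As in \cite{No,OY}, the fixed locus of $\tau$ is a union of components. Indeed, it is closed since the space is Hausdorff. It is open since $\tau$ preserves the central charge map, which is locally injective. So we only need to know when $\tau$ fixes $T_K\sigma_0$.

It certainly does if $\tau\in\Aut(k/K)$. Conversely, if $\tau$ fixes $T_K\sigma_0$, then it permutes the simple objects $T_KS_\chi$ of the heart $T_K\mathcal A_0$. These have distinct classes in $K_0(\cD_0)$, on which $\tau$ acts trivially. So $\tau$ fixes each of them, and $\tau\in\Aut(k/K)$ by \ref{detect}.

Now let $k=\Qb$ and $\tau\neq1$. The pointwise stabiliser of $\tau\mathcal C_K$ is $\Aut(k/\tau K)$, so it suffices to find $K$ with $\tau K\neq K$. Choose $\alpha$ with $\beta=\tau\alpha\neq\alpha$, and a Galois number field $L$ containing $\alpha$. By Hilbert's irreducibility theorem, there is $q\in\Q$ such that $(\alpha+q)(\beta+q)$ is not a square in $L$. Then $K=L(\sqrt{\alpha+q})$ differs from $\tau K=L(\sqrt{\beta+q})$.
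\end{proof}

Perfect complexes over $\widehat A$ form a Krull--Schmidt category, and $E_K$ is also a spherical $\widehat A$-module. So $T_K(\widehat A)$ is a tilting complex. Recall from \cite{AI} that the left mutation of a basic silting complex $P\oplus P'$ replaces each indecomposable summand of $P$ by the cone of its minimal left $\mathrm{add}\,P'$-approximation. Right mutation is the inverse operation.

\begin{theorem}\label{tilting thm}
Under Setup \ref{setup}, if $K\neq K'$, then no sequence of silting mutations takes $T_K(\widehat A)$ to $T_{K'}(\widehat A)$.
\end{theorem}
\begin{proof}
To a basic silting complex, attach the subgroup of $\Aut(k)$ which fixes each of its indecomposable summands. Conjugation preserves minimal approximations and cones, so mutation cannot decrease this subgroup. Mutation is reversible, so the subgroup is an invariant of the mutation class.

For $T_K(\widehat A)$ this subgroup contains $\Aut(k/K)$. By \eqref{serre}, $\RHom(E_K,\widehat A)$ is nonzero and concentrated in degree $d$. So $H^{d-1}(T_K\widehat A)$ is a nonzero direct sum of copies of $E_K$. As in \ref{detect}, the subgroup is therefore exactly $\Aut(k/K)$.
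\end{proof}

\subsection{Crepant resolutions}

Let $k=\C$, let $G\subset\SL(d,\C)$ be finite abelian, and let $Y\to\C^d/G$ be a projective crepant resolution. By \cite[Theorem 3]{Ka}, there is an equivalence $\Db(\coh Y)\simeq\Db(\modu R\#G)$. It is a composite of Fourier--Mukai functors over $\C^d/G$.

\begin{cor}\label{crepant cor}
Under Setup \ref{setup}, the group of permutations of compactly supported rigid objects of $\Db(\coh Y)$ induced by Fourier--Mukai autoequivalences is not finitely generated. The category of complexes supported on the fibre over the origin has a stability manifold with infinitely many components.
\end{cor}
\begin{proof}
The equivalence identifies the Fourier--Mukai autoequivalences of $Y$ with $\DPic(A)$. Since it is linear over $\C^d/G$, it matches compact support with finite dimensional cohomology, and the fibre over the origin with $\cD_0$. Apply \ref{group thm} and \ref{stab thm}.
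\end{proof}

\subsection{A Gorenstein order of dimension three}\label{threefold sec}

The fifth variable was used only to complete an exceptional module to a spherical one. Cutting by a hypersurface has the same effect, and lowers the dimension.

Let $R=k[x_1,\dots,x_4]$, and fix $n>2N+4$. Let $M\subset\Z^4$ be spanned by the four vectors $ne_i-\one$, where $e_i$ is the standard basis, and let $G$ be the corresponding finite diagonal group. The polynomial $f=x_1^n+\dots+x_4^n$ is homogeneous of degree $\one$ modulo $M$. Put
\[
R'=R/(f),\qquad A'=R'\#G.
\]
The graded canonical module of $R'$ is $R'(\deg f-\one)=R'$. So $A'$ is a Gorenstein order of Krull dimension three. It is defined over $\Q$, and \S\ref{auto conv} applies to it with $d=3$.

\begin{prop}
The complex $E'_K=E_K\otimes^{\mathbf L}_RR'$ is spherical over $A'$. With $T_K$ the twist around $E'_K$, the conclusions of Theorems \ref{group thm} and \ref{stab thm} hold for $A'$.
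\end{prop}
\begin{proof}
We first check that $M\cap[-N,N]^4=0$. The coordinates of a vector of $M$ are congruent modulo $n$, so such a vector is a multiple of $\one$. But $M\cap\Z\one=(n-4)\Z\one$ and $n-4>N$.

Write $E=E_K$ and $B=R\#G$. As in \ref{spherical thm}, \eqref{koszul} and \eqref{ext formulas} now give
\[
\Ext^*_B(E,E)=k,\qquad\Ext^*_B(E,E(-\one))=k[-4].
\]
They also show that $K$ is the field of definition of $E$ as a $B$-module.

Since $n>m$, the polynomial $f$ kills $E$. So the perfect complex $E'_K$ restricts to $E\oplus E(-\one)[1]$ over $B$. By adjunction,
\[
\Ext^*_{A'}(E'_K,E'_K)=\Ext^*_B\bigl(E,\,E\oplus E(-\one)[1]\bigr)=k\oplus k[-3].
\]

The module $E$ has finite length, so it has projective dimension $4$ over $B$. Choose a vertex simple $S$ with $\Ext^4_B(E,S)\neq0$. We have $\RHom_{A'}(E'_K,S)=\RHom_B(E,S)$, and the top cohomology of $E'_K$ is $H^0(E'_K)=E$. So \eqref{twist} gives
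\[
H^3(T_KS)\cong\Ext^4_B(E,S)\otimes_kE.
\]
Hence \ref{detect} holds for $A'$. The vertex simples of $A'$ are rigid, and the proofs of \ref{group thm} and \ref{stab thm} use nothing else.
\end{proof}

\begin{remark}\label{two variables}
To treat the polynomial ring in three variables by the method of \S\ref{sph sec}, one would need Lemma \ref{graded} in two variables. That statement is false, since every rigid finite dimensional $\Z^2$-graded $k[x,y]$-module $X$ is defined over $\Q$.

To see this, note that each row $X_j$ of $X$ is a graded $k[x]$-module. It is thus a sum of interval modules, and is defined over $\Q$. The action of $y$ is a point of the affine space $\prod_j\Hom_{k[x]}(X_j,X_{j+1})$ of graded maps. By rigidity, the points giving a module isomorphic to $X$ form a nonempty Zariski open subset, and this subset contains a rational point.

We do not know whether Lemma \ref{graded} has an analogue in three variables. Such an analogue would extend our results to $d=4$.
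\end{remark}

\end{document}
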